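\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\HH{\mathbb{H}}
\newcommand\DD{\mathbb{D}}
\newcommand\OO{\mathcal{O}}
\newcommand\CP{\mathbb{C}P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Simply-connected symplectic Fano manifolds]{Simply-connected symplectic Fano manifolds and the Hard Lefschetz property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact symplectic manifold is called symplectic Fano if its symplectic form represents its first Chern class. The non-K\"ahler examples of Reznikov and Fine--Panov are twistor spaces of hyperbolic manifolds, and it is their infinite fundamental groups that set them apart from Fano varieties. We show that the difference survives without the fundamental group. In every even dimension $\geq 24$ we construct infinitely many simply-connected symplectic Fano manifolds which violate the Hard Lefschetz property and are not homotopy equivalent to any Fano variety. In dimensions $\geq 36$ they can be chosen not to have the homotopy type of any compact K\"ahler manifold.

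The Betti numbers and the volumes of these manifolds are unbounded in each dimension, so the boundedness theorem of Koll\'ar, Miyaoka and Mori fails for simply-connected symplectic manifolds. Their Boothby--Wang fibrations give simply-connected positive $K$-contact manifolds which carry no Sasakian structure.
\end{abstract}
\maketitle

\section{Introduction}

A smooth Fano variety has a K\"ahler form in its first Chern class. Forgetting the complex structure leads to the notion of a {\bf symplectic Fano manifold}, also called a positive monotone manifold. This is a compact connected symplectic manifold $(X,\omega)$ such that $[\omega]=c_1(X)$ in $H^2(X,\R)$.

In algebraic geometry, the Fano condition is very restrictive. Smooth Fano varieties are simply-connected, and by a theorem of Koll\'ar, Miyaoka and Mori \cite{KMM92} they form finitely many deformation families in each dimension. It is natural to ask how much of this rigidity is symplectic. In dimension four all of it is: by work of Gromov, McDuff, Taubes and Ohta--Ono, a symplectic Fano four-manifold is diffeomorphic to a del Pezzo surface \cite{OO96}. In dimension six, Fine and Panov \cite{FP15} conjectured the analogous statement in the presence of a Hamiltonian circle action. Results supporting this conjecture were obtained in \cite{LP19} and \cite{CK23}, and boundedness theorems for certain torus actions in higher dimensions were recently proved in \cite{KSZ26}.

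In the opposite direction, the twistor space of a compact oriented hyperbolic manifold of even dimension $\geq 6$ is symplectic Fano, and is not K\"ahler. These examples are due to Reznikov \cite{Re93} and Fine--Panov \cite{FP10}, and start in dimension twelve. All of them have infinite fundamental group. One is thus left with the following question. \emph{Is a simply-connected symplectic Fano manifold K\"ahler, or at least homotopy equivalent to a Fano variety?} Without the condition on $c_1$, simply-connected non-K\"ahler symplectic manifolds go back to McDuff \cite{McD84}. Her construction uses a small symplectic blow-up, whereas the Fano condition prescribes the size of a blow-up, and this size is large. To our knowledge, the question has remained open in every dimension $\geq 6$.

In this paper we answer it in the negative. For every $n\geq 12$, we construct infinitely many simply-connected symplectic Fano manifolds of dimension $2n$ which do not satisfy the Hard Lefschetz property. Their total Betti numbers and their Chern numbers $c_1^n$ tend to infinity, and none of them is homotopy equivalent to a Fano variety. For $n\geq 18$ they can be chosen not to be homotopy equivalent to any compact K\"ahler manifold. This is Theorem \ref{main}.

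Our application to contact geometry draws on Lin's work \cite{Lin13} on Lefschetz contact manifolds. He used a Gysin sequence to show that the Hard Lefschetz property passes back and forth between a $K$-contact manifold and its transverse symplectic geometry. He then separated $K$-contact from Sasakian geometry without any help from the fundamental group, by forming Boothby--Wang fibrations over simply-connected symplectic manifolds with a controlled Lefschetz defect. By the same Gysin sequence, $c_1(X)$ is a multiple of an integral class $[\omega]$ exactly when the Boothby--Wang contact structure has vanishing real first Chern class. Our examples have a Lefschetz defect under this additional constraint. Lin's theorem then converts the defect into a non-zero cup product on the total space. This yields simply-connected \emph{positive} $K$-contact manifolds without Sasakian structures in every odd dimension $\geq 25$, see Theorem \ref{main-contact}. For examples without the positivity requirement we refer to \cite{HT14}, \cite{Lin13}, \cite{MuR26} and the references therein.

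The construction has three ingredients. The first is an idea of Fine and Panov \cite{FP10}, who obtained simply-connected symplectic six-manifolds with $c_1=0$ by resolving twistor spaces of hyperbolic orbifolds whose groups are generated by torsion. In their setting the resolution may be arbitrarily small. In ours it has a fixed size, so the singular points must be far apart, while their isotropy groups must still generate the whole lattice. The second ingredient reconciles these two demands. We replace hyperbolic space by a product of hyperbolic spaces and use an irreducible lattice. By Margulis' normal subgroup theorem, the torsion elements then generate a subgroup of finite index, however sparse their fixed points are. The third ingredient is the method of geodesic cycles of Millson and Raghunathan \cite{MR81}, which supplies the cohomology class responsible for the Lefschetz defect.

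Section \ref{review-contact} recalls the Lefschetz property in symplectic and contact geometry. Section \ref{review-twistor} contains the facts on twistor spaces and lattices that we use. Section \ref{construction} constructs the lattices and the resolutions. Section \ref{examples} studies the cohomology of the resulting manifolds and proves the two main theorems.

\section{Review of the Lefschetz property and contact geometry}\label{review-contact}

Unless stated otherwise, cohomology has real coefficients, and compact manifolds are connected and have no boundary. We refer to \cite{BG08} for background on $K$-contact and Sasakian manifolds.

\begin{definition} Let $X$ be a compact manifold of dimension $2n$. A class $\kappa\in H^2(X)$ has the {\bf Hard Lefschetz property} if multiplication by $\kappa^{n-k}$ is an isomorphism $H^k(X)\to H^{2n-k}(X)$ for every $0\leq k\leq n$.
\end{definition}

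Every K\"ahler class on a compact complex manifold has this property.

Let $(P,\eta)$ be a compact $K$-contact manifold of dimension $2n+1$. Denote by $H^*_B(P)$ the basic cohomology of the Reeb flow, and by $L$ the multiplication by $[d\eta]$. Then $H^k_B(P)=0$ for $k>2n$, and there is an exact sequence \cite[Sec. 7.2]{BG08}
\begin{equation}\label{gysin}
\cdots\to H^{k-2}_B(P)\xrightarrow{\ L\ }H^k_B(P)\xrightarrow{\ i_*\ }H^k(P)\to H^{k-1}_B(P)\xrightarrow{\ L\ }\cdots,
\end{equation}
in which $i_*$ is a ring homomorphism. One says that $(P,\eta)$ has the {\bf transverse Hard Lefschetz property} if $L^{n-k}:H_B^k(P)\to H_B^{2n-k}(P)$ is an isomorphism for $0\leq k\leq n$. Compact Sasakian manifolds have this property \cite{EK90}.

\begin{theorem}(\cite[Lemma 4.1, Thm. 4.4]{Lin13})\label{lin} A compact $K$-contact manifold $(P,\eta)$ of dimension $2n+1$ has the transverse Hard Lefschetz property if and only if it has the Hard Lefschetz property in the sense of \cite{CNY15}. In this case $i_*:H^k_B(P)\to H^k(P)$ is onto for every $k\leq n$.
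\end{theorem}

We will use the following consequence, whose conclusion involves only the cohomology ring of $P$. Vanishing results of this kind are well known in the Sasakian and CR settings, cf. \cite{Bu92}.

\begin{lemma}\label{cup} Let $(P,\eta)$ be a compact $K$-contact manifold of dimension $2n+1$ with the Hard Lefschetz property. If $x_1,\dots,x_l\in H^*(P)$ have degrees $\leq n$, and the sum $k$ of their degrees is $>n$, then $x_1\cdots x_l=0$.
\end{lemma}

\begin{proof} By Theorem \ref{lin}, each $x_j$ lies in the image of $i_*$. So the product equals $i_*y$ for some $y\in H^k_B(P)$. If $k>2n$, then $y=0$. Otherwise $y$ lies in the image of $L^{k-n}$, and $i_*y=0$ by the exactness of (\ref{gysin}).
\end{proof}

Now let $(X,\omega)$ be a simply-connected symplectic Fano manifold. Then $H^2(X,\Z)=\mathrm{Hom}(\pi_2(X),\Z)$, so $c_1(X)=\nu e$ for a positive integer $\nu$ and a surjective homomorphism $e$. Let $\pi:P\to X$ be the circle bundle with Euler class $e$. The homotopy exact sequence shows that $P$ is simply-connected. By the Boothby--Wang construction, $P$ carries a $K$-contact form $\eta$ with $d\eta=\pi^*\omega/\nu$. Here $H^*_B(P)=H^*(X)$ and $i_*=\pi^*$. The basic first Chern class equals $\nu[d\eta]$. We call a $K$-contact manifold {\bf positive} if its basic first Chern class is a positive multiple of $[d\eta]$, and we refer to $P$ as the Boothby--Wang fibration of $X$.

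\section{Review of twistor spaces and arithmetic lattices}\label{review-twistor}

Let $\R^{6,1}$ have the basis $e_0,\dots,e_6$ and the form $\langle x,x\rangle=-x_0^2+x_1^2+\dots+x_6^2$. Let $\HH^6$ be the component of $\{\langle x,x\rangle=-1\}$ containing $e_0$, and let $G=SO_0(6,1)$. The group $G$ has trivial center. Let $J_0$ be the complex structure on $\R^6=e_0^\perp$ with $J_0e_{2j-1}=e_{2j}$, and let $U(3)\subset SO(6)$ be its centralizer. The {\bf twistor space} of $\HH^6$ is
\[ Z=G/U(3).\]
It fibers over $\HH^6$. The fiber is the space $F=SO(6)/U(3)\cong\CP^3$ of complex structures $J=gJ_0g^{-1}$, $g\in SO(6)$. We write $E=G\times_{U(3)}\C^3$ for the tautological bundle on $Z$. As an oriented real bundle, it is the pull-back of $T\HH^6$.

Consider the left invariant one form on $G$ given at $g$ by
\[ \alpha=\sum_{j=1}^3\langle d(ge_{2j-1}),\,ge_{2j}\rangle .\]
It is invariant under right translation by $U(3)$, and $\sqrt{-1}\,\alpha$ restricts to the complex trace on $\mathfrak u(3)$. So $\sqrt{-1}\,\alpha$ defines a $G$-invariant connection on $\det E$, with first Chern form
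\[ \omega_Z=-\frac{1}{2\pi}\,d\alpha. \]
The next lemma says that $\alpha$ is a Boothby--Wang contact form on the anticanonical circle bundle $G/SU(3)$. We include the proof in order to fix signs and constants.

\begin{lemma}(\cite{Re93}, \cite{FP10})\label{twistor-fano} The form $\omega_Z$ is symplectic. It tames a $G$-invariant almost complex structure whose anticanonical bundle is $G$-equivariantly isomorphic to $\det E$.
\end{lemma}

\begin{proof} The tangent space of $Z$ at the base point is $\mathfrak m\oplus\mathfrak p$. Here $\mathfrak m$ consists of the elements of $\mathfrak{so}(6)$ anticommuting with $J_0$. The space $\mathfrak p$ consists of the maps $X_v$, $v\in\R^6$, given by $X_ve_0=v$ and $X_vw=\langle v,w\rangle e_0$ for $w\in\R^6$. The form $\alpha$ vanishes on $\mathfrak p$, and $\alpha(A)=-\frac12\tr(J_0A)$ on $\mathfrak{so}(6)$. From $d\alpha(\cdot,\cdot)=-\alpha([\cdot,\cdot])$ we get, for $A,A'\in\mathfrak m$,
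\[ d\alpha(A,A')=\tr(J_0AA'),\qquad d\alpha(A,X_v)=0,\qquad d\alpha(X_v,X_w)=\langle J_0v,w\rangle .\]
In particular $2\pi\omega_Z(A,J_0A)=-\tr A^2$ and $2\pi\omega_Z(X_v,X_{-J_0v})=|v|^2$. So $\omega_Z$ tames the $U(3)$-invariant complex structure $A\mapsto J_0A$, $X_v\mapsto X_{-J_0v}$.

Both summands have complex dimension three. The element $e^{\theta J_0}$ acts with weight $2$ on $\mathfrak m$ and with weight $-1$ on $\mathfrak p$, hence with weight $3$ on the top exterior power of their sum. Since every character of $U(3)$ is a power of $\det$, this exterior power is $\det$.
\end{proof}

By a {\bf point reflection} of $\HH^6$, or of a product of copies of $\HH^6$, we mean the geodesic symmetry about a point. This point is its only fixed point, and is called its {\bf center}. The point reflection of $\HH^6$ with center $e_0$ is $\sigma_0=\mathrm{diag}(1,-1,\dots,-1)\in G$.

We need a normal form for $\omega_Z$ which is valid arbitrarily far from a given fiber. For $\HH^4$, the analogous global description of the twistor space is given in \cite{FP10}.

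\begin{lemma}\label{normal-form} There is a diffeomorphism $Z\cong F\times\R^6$, with coordinates $(J,z)$, which has the following properties.
\begin{itemize}
\item[a)] The map $z$ is the pull-back of a diffeomorphism $\HH^6\to\R^6$, and $|z|^2=\cosh\rho-1$, where $\rho$ is the distance to $e_0$.
\item[b)] We have $\omega_Z=\omega_F-\frac1{2\pi}d\langle Jz,dz\rangle$, where $\omega_F$ is the restriction of $\omega_Z$ to $F$.
\item[c)] The circle action $(J,z)\mapsto(J,e^{-\theta J}z)$ is Hamiltonian, and its moment map is a constant multiple of $|z|^2$. For $\theta=\pi$ it agrees with the action of $\sigma_0$.
\end{itemize}
\end{lemma}

\begin{proof} Every element of $G$ is uniquely a product $bg$, where $b=\exp X_v$ and $g\in SO(6)$. Write $v=\rho\mathbf n$ with $|\mathbf n|=1$, and set
\[ J=gJ_0g^{-1},\qquad z=\sqrt2\,\sinh(\rho/2)\,\mathbf n .\]
The map $v\mapsto z$ is a diffeomorphism of $\R^6$. This gives the required diffeomorphism and proves a).

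Put $c=\cosh\rho$ and $\mathbf m=(c-1)\mathbf n+(\sinh\rho)e_0$. For $w\in\R^6$ we have $bw=w+\langle w,\mathbf n\rangle\mathbf m$. Since $\langle\mathbf m,\mathbf m\rangle=2-2c$, we find for $w'\in\R^6$ that
\[ \langle \mathbf m,bw'\rangle=-(c-1)\langle\mathbf n,w'\rangle,\qquad \langle d\mathbf m,bw'\rangle=(c-1)\langle d\mathbf n,w'\rangle. \]
Therefore
\[ \langle (db)w,bw'\rangle=(c-1)\big(\langle w,\mathbf n\rangle\langle d\mathbf n,w'\rangle-\langle w,d\mathbf n\rangle\langle\mathbf n,w'\rangle\big).\]
Take $w=ge_{2j-1}$ and $w'=ge_{2j}=Jw$, and sum over $j$. The result is $(c-1)\langle J\mathbf n,d\mathbf n\rangle=\langle Jz,dz\rangle$. Hence $\alpha=\alpha|_{SO(6)}+\langle Jz,dz\rangle$ for $z\neq0$, and by continuity everywhere. This proves b).

Since $dJ$ is skew and anticommutes with $J$, the endomorphism $J\,dJ$ is skew as well. So $(dJ)z$ is orthogonal to both $z$ and $Jz$. It follows that the one form $\langle Jz,dz\rangle$ is invariant under the circle action. Its value on the generator is $-|z|^2$, so the first assertion of c) follows from Cartan's formula. The second follows from $\sigma_0\exp(X_v)g=\exp(X_{-v})(-g)$.
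\end{proof}

We turn to lattices. Fix an integer $r\geq2$, and put $\DD=(\HH^6)^r$. Choose a totally real number field $k$ of degree $r+1$, with ring of integers $\OO$ and embeddings $\tau_0,\dots,\tau_r$. Choose $\delta\in\OO$ with $\tau_0(\delta)<0$ and $\tau_i(\delta)>0$ for $i\geq1$, and consider on $k^7$ the quadratic form
\[ q(v)=-\delta v_0^2+v_1^2+\dots+v_6^2 .\]
It is positive definite at $\tau_0$. For $1\leq i\leq r$, the map
\[ v\mapsto v^{(i)}=\big(\sqrt{\tau_i(\delta)}\,\tau_i(v_0),\tau_i(v_1),\dots,\tau_i(v_6)\big)\]
carries $q$ to the form of $\R^{6,1}$. These maps embed $SO(q,\OO)$ in $SO(6,1)^r$. Let
\[ \Lambda=SO(q,\OO)\cap G^r. \]
We use four classical results.

\begin{theorem}(\cite{BHC62}, \cite{MT62})\label{arithmetic} The group $\Lambda$ is a cocompact irreducible lattice in $G^r$.
\end{theorem}

\begin{theorem}(\cite[Ch. IV]{Ma91})\label{margulis} For $r\geq 2$, every non-trivial normal subgroup of an irreducible lattice in $G^r$ has finite index.
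\end{theorem}

\begin{theorem}(\cite[Ch. VII, Sec. 4]{BW00})\label{vanishing} Let $\Gamma$ be a cocompact irreducible lattice in $G^r$. In degrees less than the real rank $r$, every cohomology class of $\Gamma\backslash\DD$ is represented by a $G^r$-invariant form on $\DD$. In particular, $H^2(\Gamma\backslash\DD)=0$ if $r\geq3$.
\end{theorem}

\begin{theorem}(\cite[Thm. 1]{Ch51})\label{chevalley} For every number field $K$ there is a positive integer $N_0$ such that every unit of $K$ which is congruent to $1$ modulo $N_0$ is a square in $K$.
\end{theorem}

\section{Symplectic Fano resolutions of twistor orbifolds}\label{construction}

We keep the notation of Section \ref{review-twistor}, and denote by $\vol_i$ the volume form of the $i$-th factor of $\DD$. Recall that the real cohomology of the quotient of a manifold by a properly discontinuous action is computed by the invariant differential forms.

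\begin{proposition}\label{lattice} For every $C>0$ there is a subgroup $\Gamma\subset\Lambda$ of finite index with the following properties.
\begin{itemize}
\item[a)] Every non-trivial element of finite order in $\Gamma$ is a point reflection of $\DD$. These elements generate $\Gamma$, and $\Gamma$ has a torsion-free subgroup $\Gamma^+$ of index two.
\item[b)] The centers of two distinct point reflections in $\Gamma$ are at distance $>C$.
\item[c)] There is a closed $\Gamma$-invariant $r$-form $\varphi$ on $\DD$ whose class in $H^r(\Gamma\backslash\DD)$ is non-zero, and such that $\varphi\wedge\vol_i=0$ for $1\leq i\leq r$.
\end{itemize}
\end{proposition}

\begin{proof} For $v\in k^7$ write $v'=(v_2,\dots,v_6)$. For a positive integer $N$, let $\Lambda(N)$ be the normal subgroup of $\Lambda$ consisting of the matrices congruent to the identity modulo $N$.

{\bf Step 1.} We choose a reflection and a level. The matrix $\sigma_0$ belongs to $\Lambda$. There are points of $\HH^6$ arbitrarily far from both hyperplanes $x_1=0$ and $x_2=0$. Since $\Lambda$ is cocompact, there is therefore $\gamma\in\Lambda$ such that $w=\gamma e_0$ satisfies $w_1w_2\neq0$. Put $\sigma=\gamma\sigma_0\gamma^{-1}$. It fixes $w$ and equals $-1$ on the $q$-orthogonal complement of $w$. Hence
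\[ (\sigma e_1)'=-2w_1w'/\delta\neq0 .\]
Like $\sigma_0$, the matrix $\sigma$ is congruent to the identity modulo $2$.

Let $K=k(\sqrt\delta)$, and let $N_0$ be given by Theorem \ref{chevalley}. Choose a multiple $N>12$ of $2N_0$ such that
\begin{itemize}
\item[1)] $(\sigma e_1)'\not\equiv0$ modulo $N$;
\item[2)] every non-trivial element of $\Lambda(N)$ moves every point of $\DD$ by more than $2C$.
\end{itemize}
Both conditions hold for all large $N$. Indeed, a non-zero element of $\OO$ is divisible by only finitely many rational integers, which gives 1). By cocompactness, the elements of $\Lambda$ moving some point by at most $2C$ form finitely many conjugacy classes. Since $\Lambda(N)$ is normal, the same remark gives 2). Note that 2) forces $\Lambda(N)$ to be torsion-free, because an isometry of $\DD$ of finite order has a fixed point. Set
\[ \Gamma_0=\Lambda(N)\cup\sigma\Lambda(N). \]

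{\bf Step 2.} We prove a) and b). Let $g\in\Gamma_0$ be non-trivial and of finite order. Then $g\in\sigma\Lambda(N)$ and $g^2=1$. The trace of the $7\times7$ matrix $g$ is an integer of absolute value at most $7$, and it is congruent to $\tr\sigma=-5$ modulo $N$. So it equals $-5$, and the fixed space of $g$ is a line. In each factor, $g$ has a fixed point in $\HH^6$, which must span this line. Thus $g$ is a point reflection of $\DD$.

Let $g_1,g_2\in\Gamma_0$ be point reflections with centers $p_1\neq p_2$. Then $g_2g_1$ lies in $\Lambda(N)$, and moves $p_1$ by twice the distance between $p_1$ and $p_2$. By 2), this distance exceeds $C$.

Let $\Gamma$ be the subgroup generated by all point reflections in $\Gamma_0$. It is normal in $\Gamma_0$ and contains $\sigma$. By Theorems \ref{arithmetic} and \ref{margulis}, it has finite index. With $\Gamma^+=\Gamma\cap\Lambda(N)$, properties a) and b) follow.

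{\bf Step 3.} We define $\varphi$. Let $f:\R\to\R$ be smooth and non-decreasing, with $f'$ supported in $[-1,1]$ and $f'(0)>0$. Denote a point of $\DD$ by $(y_1,\dots,y_r)$. For $v$ in the orbit $\Gamma_0e_1\subset\OO^7$, put
\[ \varphi_v=d f(\langle y_1,v^{(1)}\rangle)\wedge\dots\wedge d f(\langle y_r,v^{(r)}\rangle),\qquad \varphi=\sum_{v\in\Gamma_0e_1}\varphi_v .\]
On the support of $\varphi_v$ we have $|\langle y_i,v^{(i)}\rangle|\leq1$ for every $i$. Since $q(v)=1$, the positive definite form $\langle\cdot,\cdot\rangle+2\langle y_i,\cdot\rangle^2$ is then at most $3$ on $v^{(i)}$. Moreover $q$ is definite at $\tau_0$. So if the support of $\varphi_v$ meets a given compact set, all conjugates of the coordinates of $v$ are bounded. This leaves finitely many $v$, and the sum is locally finite. The form $\varphi$ is closed and $\Gamma_0$-invariant. Each $\varphi_v$ contains as a factor a one form pulled back from the $i$-th copy of $\HH^6$, so $\varphi\wedge\vol_i=0$.

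{\bf Step 4.} We show that $\varphi$ has positive integral over a torus. Let $A\cong\R^r$ be the flat in $\DD$ given by
\[ y_i=(\cosh t_i,\sinh t_i,0,\dots,0),\qquad 1\leq i\leq r. \]
Suppose that the support of $\varphi_v$ meets $A$ at $(y_1,\dots,y_r)$. The component of $v^{(i)}$ in the plane spanned by $e_0,e_1$ has square at least $-\langle y_i,v^{(i)}\rangle^2\geq-1$. Hence
\[ \tau_i(v_2^2+\dots+v_6^2)\leq2 \]
for $i\geq1$. The same inequality holds for $i=0$, where $q$ is definite. Every element of $\Gamma_0$ is congruent to the identity modulo $2$. So for $j\geq2$ the number $v_j/2$ is an algebraic integer, all of whose conjugates have absolute value less than one. It follows that $v'=0$.

By 1), the vector $v$ cannot lie in $\sigma\Lambda(N)e_1$. Thus $v\equiv e_1$ modulo $N$. Since $v_1^2-\delta v_0^2=1$, the number $v_1+v_0\sqrt\delta$ is a unit of $K$ congruent to $1$ modulo $N_0$. It is therefore a square, and is positive under both real embeddings of $K$ extending $\tau_i$, for each $i\geq1$. This means that $v^{(i)}=(\sinh s_i,\cosh s_i,0,\dots,0)$ for some real number $s_i$. On $A$ we obtain
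\[ \langle y_i,v^{(i)}\rangle=\sinh(t_i-s_i). \]
Consequently every $\varphi_v$ restricts to a non-negative multiple of $dt_1\wedge\dots\wedge dt_r$ on $A$. For $v=e_1$ this multiple is positive at the origin.

The field $K$ has $2r$ real places and one complex place. By Dirichlet's unit theorem, the solutions in $\OO$ of $a^2-\delta b^2=1$ form a group of rank $2r-r=r$. This group embeds in $SO(q,\OO)$, acting by
\[ e_0\mapsto ae_0+\delta be_1,\qquad e_1\mapsto be_0+ae_1 \]
and fixing $e_2,\dots,e_6$. A subgroup of finite index lies in $\Gamma$ and acts on $A$ as a lattice of translations. The integral of $\varphi$ over the quotient torus is positive. By Stokes' theorem, $\varphi$ has no $\Gamma$-invariant primitive. This proves c).
\end{proof}

We now construct the manifolds. Give $Z^r$ the product symplectic form, and set
\[ R=3r-2. \]
By Lemma \ref{normal-form}, each point $p\in\DD$ determines coordinates $(J,z)\in F^r\times\R^{6r}$ on $Z^r$, once we choose an element of $G^r$ taking the base point to $p$. The function
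\[ \mu_p=|z|^2=\sum_{i=1}^r\big(\cosh \mathrm{dist}(y_i,p_i)-1\big) \]
is, up to a constant factor, a moment map for the diagonal circle action. The point reflection with center $p$ acts as the element $-1$ of this circle.

Take $C$ so large that the sets $\{\mu_p\leq R+1\}$ and $\{\mu_{p'}\leq R+1\}$ are disjoint whenever $p$ and $p'$ are at distance $>C$. Let $\Gamma$ be given by Proposition \ref{lattice}, and put
\[ B=\Gamma\backslash\DD,\qquad Y=\Gamma\backslash Z^r .\]
The centers of the point reflections in $\Gamma$ form finitely many orbits, represented by $p_1,\dots,p_s$. The stabilizer of each center has order two, and $\Gamma$ acts freely on the complement of the centers. Thus $Y$ is a compact symplectic orbifold. It contains disjoint open subsets
\[ U_j=\{\mu_{p_j}<R+1\}/\pm1,\qquad 1\leq j\leq s, \]
and its singular set consists of the loci $\{z=0\}\cong F^r$ in these subsets.

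Away from $z=0$, the circle $S^1/\pm1$ acts freely on $U_j$. We perform a symplectic cut \cite{Le95} at the level $R$ in each $U_j$. That is, we remove $\{\mu_{p_j}<R\}$ and collapse the circle orbits in $\{\mu_{p_j}=R\}$. The result is a compact smooth symplectic manifold $(X_\Gamma,\omega)$ of dimension $12r$. It contains disjoint connected symplectic submanifolds $D_1,\dots,D_s$ of codimension two, each of which is a $\CP^{3r-1}$-bundle over $F^r$. The complement of $D=\bigcup_jD_j$ is symplectomorphic to the open set $Y\setminus\bigcup_j\{\mu_{p_j}\leq R\}$.

\begin{theorem}\label{resolution} The manifold $(X_\Gamma,\omega)$ is simply-connected and symplectic Fano.
\end{theorem}

\begin{proof} Write $X=X_\Gamma$.

{\bf Step 1.} We show that $c_1(X)=[\omega]$. By Lemma \ref{twistor-fano}, the anticanonical bundle of $Z^r$ has a $G^r$-invariant connection whose first Chern form is the symplectic form. This connection descends to $X\setminus D$, so $c_1(X)-[\omega]$ vanishes there. By the Thom isomorphism and the exact sequence of the pair $(X,X\setminus D)$,
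\begin{equation}\label{defect} c_1(X)-[\omega]=\sum_j\lambda_j[D_j] \end{equation}
for some real numbers $\lambda_j$. Here $[D_j]$ denotes the Poincar\'e dual of $D_j$.

Fix $j$ and $J\in F^r$, and consider $V=\{J\}\times\R^{6r}$ in the coordinates attached to $p_j$. Identify $V$ with $\C^{3r}$ by means of the complex structure $-J$. By Lemma \ref{normal-form}, the circle acts on $V$ by scalar multiplication, and the symplectic form restricts to $1/\pi$ times the standard one. The symplectic normal bundle of $V$ in $Z^r$ is an equivariant bundle over a vector space. Its fiber at the origin is $T_JF^r$, on which the circle acts trivially. So this bundle is equivariantly trivial.

The part of $V/\pm1$ lying in $U_j$ therefore cuts down to a symplectic submanifold of $X$ with trivial symplectic normal bundle. This submanifold is a neighborhood of the zero section in the line bundle of degree $-2$ over $\CP^{3r-1}$, and it meets $D_j$ transversally along the zero section. The zero section is the quotient of the sphere of radius $\sqrt R$ in $V$ by the circle. For a line $\ell_j$ in it, we get
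\begin{equation}\label{line} \int_{\ell_j}\omega=\frac1\pi\cdot\pi R=R,\qquad \int_{\ell_j}c_1(X)=3r-2,\qquad D_j\cdot\ell_j=-2 .\end{equation}
Since $R=3r-2$, evaluating (\ref{defect}) on $\ell_j$ gives $\lambda_j=0$.

{\bf Step 2.} We show that $\pi_1(X)$ is trivial. Let $\DD'$ be obtained from $\DD$ by removing the sets $\{\mu_p\leq R\}$, where $p$ runs over all the centers. These sets form a locally finite family of disjoint smooth closed balls, so $\DD'$ is simply-connected. Its preimage in $Z^r$ is an $F^r$-bundle over $\DD'$, and is simply-connected as well. The group $\Gamma$ acts freely on this preimage, with quotient $X\setminus D$. Hence $\pi_1(X\setminus D)=\Gamma$. Since $D$ has codimension two, this group maps onto $\pi_1(X)$.

Up to conjugacy, the point reflection with center $p_j$ is represented by the image of half a circle orbit in a level set of $\mu_{p_j}$ slightly above $R$. In $X$ this loop bounds a disc normal to $D_j$. So every point reflection maps to the identity in $\pi_1(X)$. By Proposition \ref{lattice} a), these elements generate $\Gamma$, and the proof is complete.
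\end{proof}

\section{Simply-connected symplectic Fano manifolds without K\"ahler structures}\label{examples}

In this section we exhibit a Lefschetz defect on $X=X_\Gamma$, and then transfer it to the Boothby--Wang fibration.

The spaces $B$ and $Y$ are quotients of the compact manifolds $B^+=\Gamma^+\backslash\DD$ and $Y^+=\Gamma^+\backslash Z^r$ by orientation preserving involutions. Their cohomology rings are the invariant parts of those of $B^+$ and $Y^+$, and satisfy Poincar\'e duality. Let $u_i\in H^2(Y)$ be the class of the symplectic form of the $i$-th factor of $Z^r$. The monomials $u_1^{k_1}\cdots u_r^{k_r}$ with $0\leq k_i\leq3$ restrict to a basis of $H^*(F^r)$. Applying the Leray--Hirsch theorem to $Y^+\to B^+$ and taking invariants, we see that they form a basis of $H^*(Y)$ as a module over $H^*(B)$.

Define a continuous map $\beta:X\to Y$ as follows. Over $U_j$ it is given by $(J,z)\mapsto(J,\psi(|z|^2)z)$, where $\psi(t)=t-R$ for $R\leq t\leq R+1$. Elsewhere it is the identity. It maps $X\setminus D$ homeomorphically onto the smooth part of $Y$, and on $D_j$ it is the bundle projection to $F^r$. Since $\beta$ has degree one, $\beta^*$ is injective. We use it to regard $H^*(B)\subset H^*(Y)$ as subrings of $H^*(X)$. Let
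\[ a=[\varphi]\in H^r(B) \]
be the non-zero class given by Proposition \ref{lattice}.

\begin{lemma}\label{ring} The following statements hold in $H^*(X)$.
\begin{itemize}
\item[a)] $H^2(X)=H^2(B)\oplus\bigoplus_i\R u_i\oplus\bigoplus_j\R[D_j]$.
\item[b)] $[\omega]-(u_1+\dots+u_r)$ is a linear combination of the classes $[D_j]$.
\item[c)] $a[D_j]=0$ and $au_i^4=0$ for all $i$ and $j$.
\item[d)] There is a class $a^\vee\in H^{5r}(B)$ such that $aa^\vee u_1^3\cdots u_r^3\neq0$.
\end{itemize}
\end{lemma}

\begin{proof} The fibers of $\beta$ are points or projective spaces. So the Leray spectral sequence gives an exact sequence
\[ 0\to H^2(Y)\to H^2(X)\to\R^s, \]
where the last map is evaluation on the lines $\ell_j$. Together with (\ref{line}) and the Leray--Hirsch basis, this proves a).

The restriction of $\beta$ to $X\setminus D$ is homotopic to the inclusion of this open set in $Y$. Hence the class in b) vanishes on $X\setminus D$, which proves b).

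The submanifold $D_j$ maps to a point of $B$, so $a$ restricts to zero on it. Thus $a[D_j]=0$. To prove the second identity in c), we work on $Y^+$. Let $E_i$ be the bundle induced by $E$ on the $i$-th factor, and let $c_1=u_i$, $c_2$, $c_3$ be its real Chern classes. The sum of its underlying real bundle and a trivial line is the flat bundle with fiber $\R^{6,1}$. So the real Pontryagin classes of $E_i$ vanish, which gives
\[ c_1^2=2c_2,\qquad c_2^2=2c_1c_3,\qquad\text{and hence}\qquad u_i^4=8u_ic_3 .\]
The class $c_3$ is the Euler class of the tangent bundle of the $i$-th factor of $\DD$. It is represented by a constant multiple of $\vol_i$. Since $\varphi\wedge\vol_i=0$, we conclude that $au_i^4=0$.

Finally, Poincar\'e duality on $B$ provides $a^\vee$ with $aa^\vee\neq0$. Then d) follows from the Leray--Hirsch basis.
\end{proof}

\begin{lemma}\label{growth} As $C\to\infty$, the volume and the total Betti number of $X_\Gamma$ tend to infinity.
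\end{lemma}

\begin{proof} The orbifold $B$ contains the quotient of a ball of radius $C/2$ by an involution. So the volumes of $B$ and of $Y$ tend to infinity. The cut removes from each $U_j$ a fraction of its volume which is less than one and depends only on $r$. This proves the first assertion.

By the Gauss--Bonnet theorem, $\chi(B^+)$ is a fixed non-zero multiple of the volume of $B^+$. The involution of $B^+$ has $s$ fixed points, so $\chi(B^+)=2\chi(B)-s$. Since $H^*(B)\subset H^*(X)$, and since $s\leq b_2(X)$ by Lemma \ref{ring}, we get
\[ |\chi(B^+)|\leq 3\dim H^*(X). \]
This proves the second assertion.
\end{proof}

For $m\geq0$, put
\[ X_{\Gamma,m}=X_\Gamma\times(\CP^1)^m, \]
where each sphere has area two. By Theorem \ref{resolution}, this is a simply-connected symplectic Fano manifold of dimension $2n$, where $n=6r+m$. We denote its symplectic form again by $\omega$, and the class of the area form of the $l$-th sphere by $h_l$. We can now answer the question raised in the introduction.

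\begin{theorem}\label{main} For every $n\geq12$, there is an infinite sequence of simply-connected symplectic Fano manifolds of dimension $2n$ with the following properties.
\begin{itemize}
\item[a)] Their symplectic classes do not have the Hard Lefschetz property. In particular, their symplectic forms are not K\"ahler for any complex structure.
\item[b)] Their total Betti numbers and their Chern numbers $c_1^n$ tend to infinity.
\item[c)] They are pairwise not homotopy equivalent, and none of them is homotopy equivalent to a smooth complex Fano variety.
\end{itemize}
If $n\geq18$, the sequence can be chosen so that none of its members is homotopy equivalent to a compact K\"ahler manifold.
\end{theorem}

\begin{proof} Take $r=2$ if $n<18$, and $r=3$ otherwise. Put $m=n-6r$, and consider the manifolds $X_{\Gamma,m}$ for a sequence of constants $C$ tending to infinity.

Let $\kappa$ be any linear combination of the classes $u_i$, $[D_j]$ and $h_l$. Every monomial of degree $3r+m+1$ in these classes is divisible by some $[D_j]$, some $u_i^4$, or some $h_l^2$. By Lemma \ref{ring} c),
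\[ a\,\kappa^{3r+m+1}=0 .\]
The class $a$ is non-zero and has degree $r$, while $n-r=5r+m\geq3r+m+1$. So multiplication by $\kappa^{n-r}$ is not injective on $H^r$, and $\kappa$ does not have the Hard Lefschetz property. By Lemma \ref{ring} b), this applies to $\kappa=[\omega]$, which proves a).

Part b) follows from Lemma \ref{growth}. By \cite{KMM92}, the Betti numbers of smooth Fano varieties of complex dimension $n$ are bounded. So c) holds after passing to a subsequence.

If $r=3$, then $H^2(B)=0$ by Theorem \ref{vanishing}. By Lemma \ref{ring} a), every class in $H^2(X_{\Gamma,m})$ is then of the form $\kappa$ considered above. No class has the Hard Lefschetz property, so $X_{\Gamma,m}$ does not have the real cohomology ring of a compact K\"ahler manifold.
\end{proof}

On the Boothby--Wang fibration, the defect becomes a homotopy invariant already for $r=2$.

\begin{theorem}\label{main-contact} For every $n\geq12$, there is a simply-connected compact positive $K$-contact manifold $P$ of dimension $2n+1$ which is not homotopy equivalent to any compact $K$-contact manifold with the Hard Lefschetz property. In particular, $P$ carries no Sasakian structure.
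\end{theorem}

\begin{proof} Take $r=2$ and $m=n-12$. Let $\pi:P\to X_{\Gamma,m}$ be the Boothby--Wang fibration. As recalled in Section \ref{review-contact}, $P$ is a simply-connected positive $K$-contact manifold.

Write $m=2t+\epsilon$ with $\epsilon\in\{0,1\}$. Put $h=h_m$ if $\epsilon=1$, and $h=1$ otherwise. Consider the classes
\[ y=a\,(u_1^3-u_1^2u_2+u_1u_2^2-u_2^3)\,h\prod_{l=1}^t(h_{2l-1}-h_{2l}),\qquad x=a^\vee u_1^3\prod_{l=1}^th_{2l-1}. \]
The cubic factor of $y$, multiplied by $u_1+u_2$, equals $u_1^4-u_2^4$. Also $(h_{2l-1}-h_{2l})(h_{2l-1}+h_{2l})=0$. So parts b) and c) of Lemma \ref{ring} give $y[\omega]=0$. On the other hand, parts c) and d) give
\[ xy=\pm\,aa^\vee u_1^3u_2^3\,h_1\cdots h_m\neq0 .\]
Hence $x$ is not a multiple of $[\omega]$ in the cohomology ring. By the exactness of (\ref{gysin}), $\pi^*x\neq0$.

The class $\pi^*x$ is a product of classes of degrees $10$ and $2$, all of which are at most $n$. Its degree is $16+2t\geq n+3$. By Lemma \ref{cup}, no compact $K$-contact manifold of dimension $2n+1$ with the Hard Lefschetz property has such a non-zero product.
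\end{proof}

\begin{remark} Theorem \ref{margulis} needs at least two factors, and this is why our examples start in dimension $24$. We do not know whether a simply-connected symplectic Fano manifold of dimension between $6$ and $22$ can fail to be K\"ahler. For $r=2$, we have not decided whether $X_\Gamma$ has the homotopy type of some K\"ahler manifold which is not Fano.

For $m\geq1$, the manifolds $X_{\Gamma,m}$ carry Hamiltonian circle actions. So the higher dimensional analogue of the conjecture of \cite{FP15} fails even for simply-connected manifolds. The fixed points of these actions are not isolated, and the questions of \cite[Sec. 7]{KSZ26} on isolated fixed points are not affected.
\end{remark}

\end{document}
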